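\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\val}{{\rm val}}
\newcommand{\mm}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Inner amenability, measure equivalence and 1-bounded entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the von Neumann algebra of every inner amenable group is strongly 1-bounded, as conjectured by Hayes and Kunnawalkam Elayavalli. In fact, its 1-bounded entropy is at most zero, and strong 1-boundedness holds for every group that is measure equivalent to an inner amenable group. The proof carries over to matrix models the comultiplication and spectral gap argument by which Drimbe showed that inner amenable groups are rigid for s-malleable deformations. Finally, we construct two finitely generated icc groups with isomorphic von Neumann algebras, exactly one of which is inner amenable. Thus, inner amenability is not an invariant of the group von Neumann algebra.
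\end{abstract}

\maketitle

\section{Introduction}

A countable group $\Gamma$ is {\it inner amenable} if its conjugation action preserves a mean that vanishes on finite sets. This notion goes back to Effros \cite{Ef75}, who showed that an icc group is inner amenable whenever $L(\Gamma)$ has property Gamma. Vaes disproved the converse \cite{Va09}, and a finitely generated counterexample has recently appeared in \cite{FG26}. This leaves the problem of finding out which features of property Gamma factors are shared by the von Neumann algebras of all inner amenable groups.

Much is known on the side of measured group theory. Inner amenable groups have vanishing first $\ell^2$-Betti number \cite{CSU13} and fixed price one \cite{TD14}, and in fact all their $\ell^2$-Betti numbers vanish \cite{TD26}. On the side of von Neumann algebras, Ding, Kunnawalkam Elayavalli and Peterson proved that $L(\Gamma)$ does not embed into a free group factor if $\Gamma$ is inner amenable and non-amenable \cite{DKEP22}. Drimbe then showed that such an algebra is rigid for every s-malleable deformation whose bimodule is mixing and weakly contained in the coarse bimodule \cite{Dr22}.

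In this paper we study the problem for free entropy. Voiculescu proved that all generating tuples of a property Gamma factor have free entropy dimension at most one \cite{Vo96}. Jung isolated the property behind this fact, called {\it strong 1-boundedness} \cite{Ju05}, and Hayes showed that it amounts to the finiteness of an invariant $h(M)\in\{-\infty\}\cup[0,\infty]$, the {\it 1-bounded entropy} \cite{Ha15}. Free group factors have $h=\infty$. Factors that have property Gamma, admit a Cartan subalgebra or are not prime have $h\le 0$. Moreover, $L(\Gamma)$ is strongly 1-bounded if $\Gamma$ has property (T) \cite{HJKE21a}, or if $\Gamma$ is finitely presented, sofic and $\beta_1^{(2)}(\Gamma)=0$ \cite{Sh16,HJKE21b}.

Hayes and Kunnawalkam Elayavalli conjectured in \cite{HKE26} that $L(\Gamma)$ is strongly 1-bounded for every inner amenable group $\Gamma$. They verified some cases, including that of finitely presented sofic groups. Our first main result proves the conjecture for the entire measure equivalence class of any inner amenable group.

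\begin{main}\label{A}
Let $\Gamma$ be a countable group that is measure equivalent to an inner amenable group. Then $L(\Gamma)$ is strongly 1-bounded.
\end{main}

Note that inner amenability is not preserved by measure equivalence \cite{DTW18}, so Theorem \ref{A} applies to more groups than the conjecture does. For inner amenable groups themselves we obtain the optimal bound.

\begin{main}\label{B}
If $\Gamma$ is a countable inner amenable group, then $h(L(\Gamma))\le 0$.
\end{main}

Let us comment on the proofs. They rest on the argument of \cite[Section 8]{Dr22}, which in turn develops an idea from \cite[Theorem 11]{TD14}. There, the comultiplication $u_g\mapsto u_g\otimes u_g$ of \cite{PV09} is applied to almost central vectors of $\ell^2(\Gamma)$, so that perturbations which are small in $\|\cdot\|_2$ barely affect them. Spectral gap then controls the deformation on the elements $k$ that are typical for the mean, and mixing transfers this control from $k$ and $gkg^{-1}$ to $g$.

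We run this argument with a pair of nearby matrix models of $\Gamma$ in place of a deformation. Spectral gap and mixing now hold only outside subspaces of small relative dimension, but such subspaces carry little entropy. We also replace conjugation by a weaker matching condition that survives measure equivalence. This bounds the entropy at one fixed scale, and a self-improvement argument in the spirit of \cite{HJKE21a} reaches all scales. For Theorem \ref{B}, we combine the mixing step with Tucker-Drob's observation that typical tuples have large centralizers \cite{TD14}. The delicate case, in which these tuples generate finite groups, is handled by a dimension count.

In view of these results, one may wonder whether $L(\Gamma)$ remembers the inner amenability of $\Gamma$. The reduced C$^*$-algebra with its trace does, while the question for $L(\Gamma)$ has remained open, see \cite{HKE26}. Some evidence for a positive answer was available: if $\Gamma$ is inner amenable and $L(\Gamma)\cong L(\Lambda)$, then $\Lambda$ is not properly proximal \cite{BIP18,IPR19} and $\beta_1^{(2)}(\Lambda)=0$ \cite{Dr22}. Our last result shows that the answer is negative.

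\begin{main}\label{C}
There exist finitely generated icc groups $\Gamma$ and $\Lambda$ such that $L(\Gamma)\cong L(\Lambda)$, $\Gamma$ is inner amenable and $\Lambda$ is not inner amenable.
\end{main}

The construction is explicit and does not depend on the rest of the paper. By Effros' theorem applied to $\Lambda$, the factor $L(\Gamma)$ does not have property Gamma. Hence, Theorem \ref{C} also recovers the existence of the examples from \cite{Va09,FG26} mentioned above.

\section{Preliminaries}

\subsection{Terminology}

All groups are countable. A mean on a set is a finitely additive probability measure defined on all its subsets. We denote by $\tr$ the normalized trace of $\mathbb M_N=\mathbb M_N(\mathbb C)$ and view $\mathbb M_N$ as a Hilbert space with the norm $\|x\|_2=\tr(x^*x)^{1/2}$. We write $\Tr$ for the non-normalized trace of an operator on a finite dimensional Hilbert space. For $u,v\in\mathbb M_N$, we have
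\begin{equation}\label{trace}
\Tr(\mathbb M_N\ni x\mapsto uxv)=N^2\,\tr(u)\,\tr(v).
\end{equation}
We often use the {\it volume bound}: the unit ball of a $d$-dimensional complex Hilbert space can be covered by at most $(1+2/\epsilon)^{2d}$ balls of radius $\epsilon$.

If $\Gamma$ is inner amenable, then there are probability measures $\mu_n$ on $\Gamma$ with
\begin{equation}\label{day}
\|\mu_n\|_\infty\to0\quad\text{and}\quad\|g\mu_ng^{-1}-\mu_n\|_1\to 0,\text{ for all }g\in\Gamma.
\end{equation}
Indeed, Day's convexity argument gives asymptotically invariant measures with pairwise disjoint finite supports, and we take their Ces\`aro averages.

\subsection{Microstates and 1-bounded entropy}

Let $\Gamma$ be a group and $W<\Gamma$ a finite subgroup. For a finite set $R\subset\Gamma$ and $\gamma>0$, let $\Omega^W_N(R,\gamma)$ be the set of maps $\pi:\Gamma\to\mathcal U(N)$ satisfying
$$
\|\pi(gh)-\pi(g)\pi(h)\|_2\le\gamma\text{ for }g,h\in R,\qquad |\tr(\pi(g))|\le\gamma\text{ for }g\in R\setminus W.
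$$
We call such maps {\it $W$-microstates}. For a finite set $F\subset\Gamma$, put $d_F(\pi,\pi')=\max_{g\in F}\|\pi(g)-\pi'(g)\|_2$. If $\Omega=\Omega_N^W(R,\gamma)$, let $\Cov(\Omega,F,\epsilon)$ be the least number of subsets of $\Omega$ of $d_F$-diameter at most $\epsilon$ whose union contains a unitary conjugate of every element of $\Omega$. Define
$$
h^W_\epsilon(F)=\inf_{R,\gamma}\ \limsup_{N\to\infty}\frac1{N^2}\log\Cov(\Omega^W_N(R,\gamma),F,\epsilon).
$$
When $W=\{e\}$ we omit it from the notation. Clearly, $h_\epsilon(F)\le h_\epsilon^W(F)$. The 1-bounded entropy of $L(\Gamma)$ is given by
$$
h(L(\Gamma))=\sup_{F,\epsilon}h_\epsilon(F).
$$
This is the description of $h$ by unitary orbits from \cite[Appendix A]{Ha15} (see also \cite{HJKE21a}), written for the canonical generators of $L(\Gamma)$. Using unitary instead of self-adjoint matrices, and sets of small diameter instead of balls, only rescales $\epsilon$. As usual, $L(\Gamma)$ is called {\it strongly 1-bounded} if $h(L(\Gamma))<\infty$. For diffuse finitely generated algebras this agrees with Jung's definition by \cite[Proposition A.16]{Ha15}.

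By the volume bound, any set of maps $\Gamma\to\mathcal U(N)$ can be partitioned into at most
\begin{equation}\label{volume}
(1+4/\epsilon)^{2|F|N^2}\text{ sets of $d_F$-diameter at most }\epsilon.
\end{equation}
In particular, $h^W_\epsilon(F)<\infty$.

We say that a statement holds for all {\it fine enough} $W$-microstates if there exist $R,\gamma$ such that it holds in $\Omega_N^W(R,\gamma)$ for every $N$. We write $o(1)$ for a quantity that tends to $0$ as $R\uparrow\Gamma$ and $\gamma\downarrow0$, uniformly in $N$ and in the microstates involved.

We record the following known fact.

\begin{proposition}[\!\!\cite{Ju05,Ha15}]\label{null}
Let $F\subset\Gamma$ be a finite set. If $\langle F\rangle$ is amenable, or if the centralizer $C_\Gamma(F)$ is infinite, then $h_\epsilon(F)\le0$ for all $\epsilon>0$.
\end{proposition}

Indeed, microstates of $\Gamma$ restrict to microstates of its subgroups. In the first case, $L(\langle F\rangle)$ is hyperfinite, so any two of its trace preserving embeddings into a matrix ultraproduct are unitarily conjugate. In the second case, we may assume that $\langle F\rangle$ is infinite. Then $L(\langle F\rangle C_\Gamma(F))$ is generated by two commuting diffuse subalgebras, and such an algebra satisfies $h\le 0$.

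\subsection{Two covering lemmas}

Fix a group $\Gamma$ and a finite subgroup $W$. For $\epsilon>0$, denote $c(\epsilon)=8\epsilon^{-2}\log(1+4/\epsilon)$.

\begin{lemma}\label{cover}
Let $a,\epsilon>0$. The following hold:
\begin{enumerate}
\item Let $\Phi$ be a linear contraction from a finite dimensional Hilbert space to $\mathbb M_N$ with $\Tr(\Phi^*\Phi)\le aN^2$. Then the image of the unit ball can be covered by at most $\exp(c(\epsilon)aN^2)$ balls of radius $\epsilon$.
\item Let $Q\subset\Gamma$ be finite and non-empty. For every fine enough $W$-microstate $\pi$, the set
$$\{v\in\mathbb M_N\mid \|v\|_2\le1,\ \|v\pi(k)-\pi(k)v\|_2\le\epsilon\text{ for all }k\in Q\}$$
can be partitioned into at most $\exp(2|W|c(\epsilon)N^2/|Q|)$ sets of diameter at most $4\epsilon$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) Let $V$ be the spectral subspace of $\Phi\Phi^*$ corresponding to $(\epsilon^2/4,\infty)$. Then $\dim V\le 4aN^2/\epsilon^2$, and the image of the unit ball lies within $\epsilon/2$ of the unit ball of $V$. We cover the latter by balls of radius $\epsilon/2$ using the volume bound.

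(2) Put $\Phi(x)=|Q|^{-1}\sum_{k\in Q}\pi(k)x\pi(k)^*$. By \eqref{trace},
$$
\Tr(\Phi^*\Phi)=\frac{N^2}{|Q|^2}\sum_{k,l\in Q}|\tr(\pi(k)^*\pi(l))|^2\le N^2\Big(\frac{|W|}{|Q|}+o(1)\Big).
$$
Every $v$ as in the statement satisfies $\|v-\Phi(v)\|_2\le\epsilon$, so (1) applies.
\hfill$\blacksquare$

The next lemma is the matricial form of the mixing step from \cite[Section 8]{Dr22}.

\begin{lemma}\label{mixing}
Let $g\in\Gamma$, $\epsilon>0$ and let $T\subset\Gamma$ be finite. Let $\nu$ be a finitely supported probability measure on $\{(k,k')\in\Gamma^2\mid gk\in k'T\}$. Assume that $\mathcal S$ is a set of fine enough $W$-microstates of size $N$ such that
$$
\sum_{k,k'}\nu(k,k')\big(\|\pi(k)-\pi'(k)\|_2+\|\pi(k')-\pi'(k')\|_2\big)\le\epsilon,\text{ for all }\pi,\pi'\in\mathcal S.
$$
Then $\mathcal S$ can be partitioned into at most $\exp\big(2|W|\,c(\epsilon/\sqrt{|T|})\,\|\nu\|_\infty N^2\big)$ sets of $d_{\{g\}}$-diameter at most $6\epsilon$.
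\end{lemma}

{\it Proof.} Fix $\pi_0\in\mathcal S$. For $\pi\in\mathcal S$ and $s\in\Gamma$, put $w_s=\pi_0(s)^*\pi(s)$. Let $(k,k')$ be in the support of $\nu$ and write $gk=k't$. Up to $o(1)$, we have $\pi(g)\pi(k)=\pi(k')\pi(t)$ and $\pi_0(g)\pi_0(k)w_t=\pi_0(k')\pi(t)$. Therefore,
\begin{align*}
\|w_g-\pi_0(k)w_t\pi_0(k)^*\|_2&=\|\pi(g)\pi_0(k)-\pi_0(g)\pi_0(k)w_t\|_2\\
&\le\|\pi(k)-\pi_0(k)\|_2+\|\pi(k')-\pi_0(k')\|_2+o(1).
\end{align*}
Put $\nu_t(k)=\nu(k,gkt^{-1})$ and define a linear contraction $\Phi:\bigoplus_{t\in T}\mathbb M_N\to\mathbb M_N$ by
$$
\Phi((x_t)_t)=\sum_{t\in T}\sum_k\nu_t(k)\,\pi_0(k)x_t\pi_0(k)^*.
$$
It does not depend on $\pi$. By averaging the previous inequality, we get $\|w_g-\Phi((w_t)_t)\|_2\le2\epsilon$. On the other hand, \eqref{trace} gives
$$
\Tr(\Phi^*\Phi)=N^2\sum_{t,k,l}\nu_t(k)\nu_t(l)\,|\tr(\pi_0(k)^*\pi_0(l))|^2\le N^2\big(|W|\,\|\nu\|_\infty+o(1)\big).
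$$
The vector $(w_t)_t$ has norm $\sqrt{|T|}$. By Lemma \ref{cover}(1), the possible values of $w_g$ are covered by the stated number of balls of radius $3\epsilon$. Since $\pi(g)=\pi_0(g)w_g$, the lemma follows.
\hfill$\blacksquare$

\section{Measure equivalence and coarse inner amenability}

In an inner amenable group, left multiplication by $g$ changes a typical element in the same way as right multiplication by $g$. We weaken this by allowing the element on the right to vary in a finite set. The definition is modelled on the failure of proper proximality \cite{BIP18}, and Proposition \ref{ME} should be compared with the measure equivalence invariance of that property \cite{IPR19}.

\begin{definition}\label{coarse}
Let $\mu$ be a probability measure on $\Gamma$, $g\in\Gamma$ and $T\subset\Gamma$. A {\it $(g,T)$-matching} of $\mu$ is a positive measure on $\{(k,k')\in\Gamma^2\mid gk\in k'T\}$ whose two marginals are bounded above by $\mu$.

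We say that $\Gamma$ is {\it coarsely inner amenable} if there are probability measures $\mu_n$ on $\Gamma$ with $\|\mu_n\|_\infty\to0$ satisfying the following: for all $g\in\Gamma$ and $\eta>0$, there is a finite set $T\subset\Gamma$ such that $\mu_n$ has a $(g,T)$-matching of mass at least $1-\eta$, for all large $n$.
\end{definition}

\begin{proposition}\label{ME}
If $\Gamma$ is measure equivalent to an inner amenable group $\Sigma$, then $\Gamma$ is coarsely inner amenable.
\end{proposition}

{\it Proof.} Let $(Z,m)$ be a measure space with commuting measure preserving actions of $\Gamma$ and $\Sigma$ that have fundamental domains $X$ and $Y$, respectively, of finite measure. We normalize $m(Y)=1$. Let $r:Z\to\Gamma$ be the $\Gamma$-equivariant map with $r^{-1}(e)=X$. Take measures $\sigma_n$ on $\Sigma$ as in \eqref{day}. Define $\kappa:\Sigma\times Y\to\Gamma$ by $\kappa(k,y)=r(ky)$ and let $\mu_n=\kappa_*(\sigma_n\times m_{|Y})$. For any $g\in\Gamma$, we have
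$$
\mu_n(g)=\sum_{k\in\Sigma}\sigma_n(k)\,m(kY\cap gX)\le\|\sigma_n\|_\infty\, m(X).
$$
Hence, $\|\mu_n\|_\infty\to0$.

Fix $g\in\Gamma$ and $\eta>0$. For $y\in Y$, let $\alpha(y)\in\Sigma$ be the element for which $y':=\alpha(y)gy$ belongs to $Y$. Then $y\mapsto y'$ is a measure preserving bijection of $Y$. Writing $k'=\alpha(y)k\alpha(y)^{-1}$, we obtain a bijection $(k,y)\mapsto(k',y')$ of $\Sigma\times Y$ which preserves the product of the counting measure and $m_{|Y}$. For $s\in\Sigma$, the function $t_s(z)=r(z)^{-1}r(s^{-1}z)$ on $Z$ is $\Gamma$-invariant, and
\begin{equation}\label{match}
g\,\kappa(k,y)=r(kgy)=r(\alpha(y)^{-1}k'y')=\kappa(k',y')\,t_{\alpha(y)}(k'y').
\end{equation}

Choose a finite set $A\subset\Sigma$ with $m(\{y\in Y\mid\alpha(y)\notin A\})<\eta/3$. For a finite set $T\subset\Gamma$, consider the $\Gamma$-invariant set $B_T=\{z\in Z\mid t_s(z)\notin T\text{ for some }s\in A\}$. Its measure in $Z/\Gamma\cong X$ tends to $0$ as $T\uparrow\Gamma$. The push-forward of $m_{|Y}$ to $Z/\Gamma$ has an integrable density, and $\Sigma$ preserves the measure of $Z/\Gamma$. Thus, we can choose $T$ such that
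$$
m(\{y\in Y\mid ly\in B_T\})<\eta/3,\text{ for all }l\in\Sigma.
$$

Consider the measure on $\Sigma\times Y$ with density $(k,y)\mapsto\min(\sigma_n(k),\sigma_n(k'))$. Its mass tends to $1$ by \eqref{day} and dominated convergence. Restrict it to the set where $\alpha(y)\in A$ and $k'y'\notin B_T$. This removes mass at most $2\eta/3$. By \eqref{match}, the push-forward of the restricted measure under $(k,y)\mapsto(\kappa(k,y),\kappa(k',y'))$ is a $(g,T)$-matching of $\mu_n$. Its mass is at least $1-\eta$ for large $n$.
\hfill$\blacksquare$

\section{Spectral gap and entropy at a fixed scale}

The goal of this section is the following estimate, in which the scale is fixed but the bound is uniform over all finite subsets of the group.

\begin{theorem}\label{fixed}
Let $\Gamma$ be a non-amenable, coarsely inner amenable group and let $W<\Gamma$ be a finite subgroup.

Then there is $C\ge0$ such that $h^W_{1/5}(F)\le C$, for every finite set $F\subset\Gamma$.
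\end{theorem}

{\it Proof.} Let $\mu_n$ be as in Definition \ref{coarse}. By Kesten's theorem, there is a finite symmetric set $S\subset\Gamma$ for which the Markov operator of the simple random walk on $\ell^2(\Gamma)$ has norm $\rho<1$. Fix $\rho<\lambda<1$ and put $\delta=1/500$, $\eta=(1-\lambda)\delta^2/5$. Take a finite set $T_0$ such that, for all $s\in S$ and all large $n$, the measure $\mu_n$ has an $(s,T_0)$-matching of mass at least $1-\eta$. We will prove the theorem with
$$C=2|S\cup T_0|\log(1+4/\eta).$$

Fix a finite set $F\subset\Gamma$ and $a>0$. Take a finite set $T$ such that, for all $g\in F$ and all large $n$, the measure $\mu_n$ has a $(g,T)$-matching of mass at least $3/4$. Let $\mu=\mu_n$, where $n$ is so large that all these matchings exist and
\begin{equation}\label{small}
4|F|\,|W|\,c(16\delta/\sqrt{|T|})\,\|\mu\|_\infty\le a.
\end{equation}
By restricting the matchings to $D\times D$, for a large finite subset $D$ of the support of $\mu$, we obtain:
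\begin{itemize}
\item an $(s,T_0)$-matching $\nu_s$ of $\mu$ of mass at least $1-2\eta$, for every $s\in S$;
\item a $(g,T)$-matching $\nu'_g$ of $\mu$ of mass at least $1/2$, for every $g\in F$.
\end{itemize}

Let $\mathcal H$ be the space of functions $f:D\to\mathbb M_N$, with $\|f\|^2=\sum_{k\in D}\mu(k)\|f(k)\|_2^2$. A $W$-microstate $\pi$ defines a vector $\hat\pi=\pi_{|D}$ in the unit ball of $\mathcal H$. Inside $\mathbb M_N\otimes\ell^2(\Gamma)$ this is the vector $\sum_{k\in D}\mu(k)^{1/2}\pi(k)\otimes\delta_k$, that is, the comultiplication of $\mu^{1/2}1_D$ with $\pi$ applied to the first leg.

For $s\in S$, define an operator $A^\pi_s$ on $\mathcal H$ by
$$
(A_s^\pi f)(k')=\sum_{k\in D}\frac{\nu_s(k,k')}{\mu(k')}\,\pi(s)f(k)\pi(k'^{-1}sk)^*.
$$
Its adjoint is given by
$$
((A_s^\pi)^*f)(k)=\sum_{k'\in D}\frac{\nu_s(k,k')}{\mu(k)}\,\pi(s)^*f(k')\pi(k'^{-1}sk).
$$
Since the marginals of $\nu_s$ are bounded by $\mu$, the scalar weights in each of these sums add up to at most $1$, and $A_s^\pi$ is a contraction by the Cauchy--Schwarz inequality. Let
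$$A^\pi=\frac1{2|S|}\sum_{s\in S}\big(A_s^\pi+(A_s^\pi)^*\big)$$
and denote by $V^\pi\subset\mathcal H$ its spectral subspace corresponding to $[\lambda,1]$.

{\bf Claim 1.} If $\pi$ is fine enough, then $\dim V^\pi\le aN^2$.

{\it Proof of Claim 1.} Let $l\ge1$. The operator $(A^\pi)^{2l}$ is the average of $(2|S|)^{2l}$ products, indexed by the formal words $s_1^{\pm1}\cdots s_{2l}^{\pm1}$. View such a product as a $D\times D$ matrix of operators on $\mathbb M_N$. Each diagonal entry is a combination, with non-negative weights of sum at most $1$, of maps $x\mapsto uxv$, where $v$ is a unitary and $u=\pi(s_1)^{\pm1}\cdots\pi(s_{2l})^{\pm1}$. By \eqref{trace}, the trace of the product has absolute value at most $|D|N^2|\tr(u)|$.

We have $|\tr(u)|=o(1)$ unless the word represents an element of $W$, and the proportion of such words is at most $|W|\rho^{2l}$. Therefore,
$$
\dim V^\pi\le\lambda^{-2l}\,\Tr((A^\pi)^{2l})\le\lambda^{-2l}|D|N^2\big(|W|\rho^{2l}+o(1)\big).
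$$
The claim follows by first taking $l$ large and then $\pi$ fine enough.
\hfill$\square$

{\bf Claim 2.} If $\pi,\pi_0$ are fine enough and $d_{S\cup T_0}(\pi,\pi_0)\le\eta$, then ${\rm dist}(\hat\pi,V^{\pi_0})\le\delta$.

{\it Proof of Claim 2.} Let $s\in S$, take $(k,k')$ in the support of $\nu_s$ and put $t=k'^{-1}sk\in T_0$. Then
$$\|\pi_0(s)\pi(k)\pi_0(t)^*-\pi(k')\|_2\le2\eta+o(1)\le3\eta.$$
It follows that
$$
{\rm Re}\,\langle A_s^{\pi_0}\hat\pi,\hat\pi\rangle=\sum_{k,k'}\nu_s(k,k')\,{\rm Re}\,\langle\pi_0(s)\pi(k)\pi_0(t)^*,\pi(k')\rangle\ge(1-2\eta)(1-3\eta)\ge1-5\eta.
$$
If $f$ is the component of $\hat\pi$ orthogonal to $V^{\pi_0}$, we get $1-5\eta\le\langle A^{\pi_0}\hat\pi,\hat\pi\rangle\le1-(1-\lambda)\|f\|^2$. Thus, $\|f\|\le\delta$.
\hfill$\square$

We now partition the set of fine enough $W$-microstates of size $N$ in three stages. First, \eqref{volume} gives at most $\exp(CN^2)$ pieces of $d_{S\cup T_0}$-diameter at most $\eta$.

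Second, fix $\pi_0$ in such a piece. By Claim 1, the unit ball of $V^{\pi_0}$ is covered by at most $(1+2/\delta)^{2aN^2}$ balls of radius $\delta$. By Claim 2, we can split the piece into that many sets $\mathcal S$ such that $\|\hat\pi-\hat\pi'\|\le4\delta$, for all $\pi,\pi'\in\mathcal S$.

Third, let $g\in F$ and let $\nu$ be the normalization of $\nu'_g$. Its marginals are bounded by $2\mu$, so $\mathcal S$ satisfies the assumption of Lemma \ref{mixing} with $\epsilon=16\delta$, and $\|\nu\|_\infty\le2\|\mu\|_\infty$. By applying the lemma for every $g\in F$ and using \eqref{small}, we split $\mathcal S$ into at most $\exp(aN^2)$ sets of $d_F$-diameter at most $96\delta<1/5$.

Altogether, $h^W_{1/5}(F)\le C+2a\log(1+2/\delta)+a$. Since $a>0$ is arbitrary, the theorem follows.
\hfill$\blacksquare$

\section{From one scale to all scales}

Recall that the {\it FC-center} of a group is the subgroup of elements with finite conjugacy class. In this section we prove the following result, which does not involve inner amenability.

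\begin{proposition}\label{scales}
Let $\Gamma$ be an infinite group with finite FC-center $W$. Let $C\ge0$ and assume that $h^W_{1/5}(F)\le C$, for every finite set $F\subset\Gamma$.

Then $h^W_\epsilon(F)\le2C$, for every $\epsilon>0$ and every finite set $F\subset\Gamma$.
\end{proposition}

The idea that close microstates are conjugate on a large corner, so that only a small corner remains to be counted, was used for property (T) algebras in \cite{HJKE21a}. We first establish the version that we need.

\begin{lemma}\label{corner}
Let $\Gamma$ have finite FC-center $W$. Let $E,R\subset\Gamma$ be finite and $\beta,\gamma>0$. There is a finite set $F'\subset\Gamma$ with the following property. If $\pi,\pi_0$ are fine enough $W$-microstates of size $N$ with $d_{F'}(\pi,\pi_0)\le1/5$, then there exist a unitary $u\in\mathbb M_N$, a projection $p\in\mathbb M_N$ of corank $n\le N/16$ and a map $\sigma:\Gamma\to\mathcal U((1-p)\mathbb M_N(1-p))\cong\mathcal U(n)$ such that:
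\begin{enumerate}
\item $\|p\pi_0(g)-\pi_0(g)p\|_2\le\beta$, for all $g\in E$;
\item $\|u\pi(g)u^*-p\pi_0(g)p-\sigma(g)\|_2\le\beta$, for all $g\in E$;
\item either $n=0$ or $\sigma\in\Omega^W_n(R,\gamma)$.
\end{enumerate}
\end{lemma}

{\it Proof.} Otherwise, there is a sequence of counterexamples for which the sets $F'$ increase to $\Gamma$ and the microstates become arbitrarily fine. In the tracial ultraproduct $(\mathcal M,\tau)$ of the matrix algebras we obtain homomorphisms $\pi,\pi_0:\Gamma\to\mathcal U(\mathcal M)$ such that $\tau\circ\pi$ vanishes outside $W$ and $\sup_g\|\pi(g)-\pi_0(g)\|_2\le1/5$.

Let $x$ be the element of minimal $\|\cdot\|_2$ in the closed convex hull of $\{\pi_0(g)\pi(g)^*\mid g\in\Gamma\}$. Then $\|x-1\|_2\le1/5$ and $\pi_0(g)x=x\pi(g)$, for all $g\in\Gamma$. The partial isometry $v$ in the polar decomposition of $x$ satisfies the same intertwining relation. Hence, $p=vv^*$ commutes with $\pi_0(\Gamma)$ and $q=1-v^*v$ commutes with $\pi(\Gamma)$. Since $(1-p)x=0$, we have $\tau(1-p)\le1/25$. Extend $v$ to a unitary $u\in\mathcal M$. Then
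$$u\pi(g)u^*=p\pi_0(g)+\sigma(g),$$
where $\sigma(g)=uq\pi(g)u^*$ defines a homomorphism into the unitary group of $(1-p)\mathcal M(1-p)$.

The function $\tau(\sigma(g))=\tau(q\pi(g))$ is constant on conjugacy classes. If $g\notin W$, then $g$ has infinitely many conjugates $g_i$ in distinct cosets of $W$. The unitaries $\pi(g_i)$ are orthonormal, so $\tau(q\pi(g_i))\to0$. This shows that $\tau(\sigma(g))=0$.

Finally, lift $u$ to a sequence of unitaries, $p$ to a sequence of projections (all equal to $1$ if $p=1$), and every $\sigma(g)$ to a sequence of unitaries of the corresponding corners. These lifts satisfy all the conclusions on a set of indices that belongs to the ultrafilter, contradiction.
\hfill$\blacksquare$

{\it Proof of Proposition \ref{scales}.} Fix $F$, $\epsilon$ and $a>0$. Put $b=\max(h^W_\epsilon(F),0)<\infty$ and $\beta=\epsilon/50$. Choose $R,\gamma$ and $C_0\ge1$ such that
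\begin{equation}\label{induct}
\Cov(\Omega_n^W(R,\gamma),F,\epsilon)\le C_0\exp((b+a)n^2),\text{ for all }n\ge1.
\end{equation}
Choose a finite set $Q\subset\Gamma$ with $2|W|c(\beta)/|Q|\le a$, and let $F'$ be given by Lemma \ref{corner} for $E=F\cup Q$.

For large $N$, every fine enough $W$-microstate has a conjugate in one of at most $\exp((C+a)N^2)$ sets of $d_{F'}$-diameter at most $1/5$. Fix such a set and an element $\pi_0$ of it. To each $\pi$ in the set we attach $u,p,\sigma$ by Lemma \ref{corner}. By Lemma \ref{cover}(2), the set splits into at most $(N+1)\exp(aN^2)$ classes, in each of which the projections $p$ have the same corank $n$ and lie within $4\beta$ of one of them, say $p_0$.

Since $p$ and $p_0$ have equal rank, there is a unitary $u'$ with $u'pu'^*=p_0$ and $\|u'-1\|_2\le2\|p-p_0\|_2\le8\beta$. Replacing $u$ by $u'u$ and $\sigma$ by $u'\sigma u'^*$, we get
$$
\|u\pi(g)u^*-p_0\pi_0(g)p_0-\sigma(g)\|_2\le17\beta,\text{ for all }g\in F.
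$$
Conjugating by a unitary of the form $p_0+w$, with $w$ in the corner of $1-p_0$, does not change $p_0\pi_0(g)p_0$. By \eqref{induct}, we may therefore assume that $\sigma$ belongs to one of at most $C_0\exp((b+a)n^2)$ sets of $d_F$-diameter at most $\epsilon$ for the normalized trace of $\mathbb M_n$. As $n\le N/16$, their diameter inside $\mathbb M_N$ is at most $\epsilon/4$. The corresponding conjugates $u\pi u^*$ form sets of $d_F$-diameter at most $34\beta+\epsilon/4<\epsilon$.

Counting these sets gives $b\le C+2a+(b+a)/256$. Since $b$ is finite and $a>0$ is arbitrary, we conclude that $b\le2C$.
\hfill$\blacksquare$

\section{Proofs of Theorems \ref{A} and \ref{B}}

\subsection{Proof of Theorem \ref{B}}

By Proposition \ref{null}, we may assume that $\Gamma$ is non-amenable. Let $\mm$ be a conjugation invariant mean on $\Gamma$ that vanishes on finite sets. The following claim is a weak form of an observation from \cite{TD14}; we include a proof.

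{\bf Claim.} For every $r\ge1$, there is a set $Q\subset\Gamma$ with $|Q|=r$ such that the set
$$D=\{k\in\Gamma\mid C_\Gamma(Q\cup\{k\})\text{ is infinite}\}$$
satisfies $\mm(D)>1/2$.

{\it Proof of the claim.} The iterated integral $\int d\mm(k_1)\cdots\int d\mm(k_r)\int d\mm(k)$ defines a mean on $\Gamma^{r+1}$ which is invariant under diagonal conjugation. Let $Z_0\subset\Gamma^{r+1}$ be the invariant set of points with finite stabilizer. Choosing a point in each orbit and averaging over the cosets of its stabilizer gives an equivariant unital positive map $\ell^\infty(\Gamma)\to\ell^\infty(Z_0)$. Since $\Gamma$ is non-amenable, $Z_0$ must have mean zero. The set of tuples for which $k_1,\dots,k_r$ are not distinct has mean zero as well. Hence, some set $Q=\{k_1,\dots,k_r\}$ has the required properties.
\hfill$\square$

Fix a non-empty finite set $F\subset\Gamma$, numbers $\epsilon,a>0$ and integers $l,r\ge1$. Let $Q$ and $D$ be as in the claim. For $g\in F$, the set $D\cap g^{-1}Dg$ has positive mean, so it contains a set $K_g$ with $l$ elements. Put
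$$J=\bigcup_{g\in F}(K_g\cup gK_gg^{-1}).$$
Then $J\subset D$ and $|J|\le2l|F|$.

Proposition \ref{null} gives $h_\epsilon(Q\cup\{k\})\le0$, for all $k\in J$. Hence, for large $N$, the fine enough microstates can be partitioned into at most $\exp(a|J|N^2)$ classes with the following property. If we fix $\pi_0$ in a class, then for every $\pi$ in that class and every $k\in J$, there is a unitary $v_k$ such that
\begin{equation}\label{vk}
\|\pi(x)-v_k\pi_0(x)v_k^*\|_2\le\epsilon,\text{ for all }x\in Q\cup\{k\}.
\end{equation}
Fix $k_0\in J$ and replace each $\pi$ by a conjugate for which $v_{k_0}=1$. Then \eqref{vk} implies
$$\|v_k\pi_0(x)-\pi_0(x)v_k\|_2\le2\epsilon,\text{ for all }x\in Q\text{ and }k\in J.$$
By Lemma \ref{cover}(2), the class splits into at most $\exp(2c(2\epsilon)|J|N^2/r)$ sets on which every $v_k$ varies by at most $8\epsilon$. By \eqref{vk}, these sets have $d_J$-diameter at most $18\epsilon$.

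For each $g\in F$, we apply Lemma \ref{mixing} to these sets, with $T=\{g\}$, with $\nu$ the uniform measure on $\{(k,gkg^{-1})\mid k\in K_g\}$, and with $36\epsilon$ in place of $\epsilon$. We obtain
$$
h_{216\epsilon}(F)\le2l|F|\Big(a+\frac{2c(2\epsilon)}r\Big)+\frac{2|F|\,c(36\epsilon)}{l}.
$$
Letting $a\to0$ and $r\to\infty$, and afterwards $l\to\infty$, we get $h_{216\epsilon}(F)\le0$. Since $F$ and $\epsilon$ are arbitrary, $h(L(\Gamma))\le0$.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{A}}

The group $\Gamma$ is infinite. If it is amenable or has infinite FC-center, then it is inner amenable and Theorem \ref{B} applies. Otherwise, let $W$ be its finite FC-center. By Proposition \ref{ME} and Theorem \ref{fixed}, the assumption of Proposition \ref{scales} holds for some $C$. Thus, $h(L(\Gamma))\le\sup_{F,\epsilon}h^W_\epsilon(F)\le2C<\infty$.
\hfill$\blacksquare$

\section{Proof of Theorem \ref{C}}

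As in \cite{Va09}, the invariant mean will come from finite subgroups of an abelian subgroup $K$. The groups $\Gamma$ and $\Lambda$ both contain elements that act on $K$ by transvections. In $\Gamma$ the transvections point inside $K$ and preserve the mean. In $\Lambda$ they point outside $K$ and destroy every invariant mean. We will see that the von Neumann algebra does not detect this difference.

Throughout this section, $\mathbb K$ denotes the field with two elements.

\subsection{A module with few invariant means}

\begin{lemma}\label{module}
There exist a countable $\mathbb K$-vector space $K$, a linear form $\chi:K\to\mathbb K$ and linear actions on $K$ of two infinite finitely generated groups $G$ and $P$ such that:
\begin{enumerate}
\item $P$ preserves $\chi$ and permutes transitively an infinite basis of $K$;
\item no $G$-invariant mean on $K\setminus\{0\}$ gives full measure to $\ker\chi$;
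\item there are probability measures $\mu_n$ on $K$ with $\|\mu_n\|_\infty\to0$ which are asymptotically invariant under $G$, under $P$ and under every map $k\mapsto k+\chi(k)z$ with $z\in\ker\chi$.
\end{enumerate}
\end{lemma}

{\it Proof.} The number of irreducible polynomials of degree $d$ in $\mathbb K[X]$ tends to infinity with $d$. So we can choose pairwise distinct irreducible polynomials $f_{n,i}$, where $n\ge1$ and $i\in\mathbb Z/4n\mathbb Z$, whose degree depends only on $n$. Let $V=\bigoplus_{n,i}\mathbb K[X]/(f_{n,i})$ and let $\varphi:V\to\mathbb K$ be a linear form which is non-zero on every summand. Put
$$K=V\oplus V,\qquad\chi(v,w)=\varphi(v),\qquad K_{n,i}=(\mathbb K[X]/(f_{n,i}))^2\subset K.$$
Let $G$ be the free group of rank three, acting on $K$ through the maps that send $(v,w)$ to $(w,v)$, to $(v+w,w)$ and to $(v+Xw,w)$. Every $K_{n,i}$ is $G$-invariant.

(1) Since $\chi$ is non-zero on $K_{n,i}$, this space has a basis $B_{n,i}$ on which $\chi=1$. Let $I_n=\bigcup_iB_{n,i}$ and $I=\bigcup_nI_n$. Choose a permutation $\sigma$ of $I$ which is a single cycle on each $I_n$ and satisfies $\sigma(B_{n,i})=B_{n,i+1}$. Pick $a_n\in B_{n,0}$ and $b_n\in B_{n,2n}$, and let $\beta$ be the product of the disjoint transpositions $(b_n\ a_{n+1})$, $n\ge1$. Then $P=\langle\sigma,\beta\rangle$ is transitive on the basis $I$, and its linear action on $K$ preserves $\chi$.

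(2) We use the ping-pong argument from the classical proofs of relative property (T), see \cite{Bu91,Sh99}. For $v\in V$, put
$$\val(v)=\inf\{j\ge0\mid\varphi(X^jv)=1\}.$$
By the Chinese remainder theorem, $\val(v)<\infty$ whenever $v\ne0$. We have $\val(v+w)=\min(\val(v),\val(w))$ if $\val(v)\neq\val(w)$, and $\val(Xw)=\val(w)-1$ if $1\le\val(w)<\infty$.

Partition $K\setminus\{0\}$ into sets $U_<$, $U_=$, $U_>$, according to whether $\val(v)$ is smaller than, equal to or larger than $\val(w)$. Assume that $\mm$ is a $G$-invariant mean on $K\setminus\{0\}$ with $\mm(\ker\chi)=1$. The first generator of $G$ shows that $\mm(U_<)=\mm(U_>)$ and that $\mm$ is concentrated on $\{\val(w)\ge1\}$. The third generator maps $(U_=\cup U_>)\cap\{\val(w)\ge1\}$ into $U_<$, and hence $\mm(U_=)=0$. The second generator maps $U_>$ into $U_=$. Thus, all three sets have mean zero, contradiction.

(3) For $0\le j\le n$, let
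$$
V_{n,j}={\rm span}(I_1\cup\dots\cup I_{n-1})\oplus\bigoplus_{i=j-n}^{j}K_{n,i}.
$$
This is a finite $G$-invariant subspace. It contains $K_{n,0}$ and meets $K_{n,2n}$ trivially, so it is $\beta$-invariant. Also, $\sigma(V_{n,j})=V_{n,j+1}$ for $j<n$. Any given $z\in\ker\chi$ belongs to all the $V_{n,j}$ once $n$ is large, and then the involution $k\mapsto k+\chi(k)z$ preserves them. Hence, we can take $\mu_n$ to be the average over $0\le j\le n$ of the uniform measures on $V_{n,j}$.
\hfill$\blacksquare$

\subsection{Two groups with the same von Neumann algebra}

Fix $K,\chi,G,P$ as in Lemma \ref{module}. By part (1), every non-zero element of $K$ has an infinite $P$-orbit. Choose $0\ne z\in\ker\chi$ and put $z_p=pz$, for $p\in P$. Let
$$
\tilde K=K\oplus\bigoplus_{p\in P}\mathbb Kz'_p\qquad\text{and}\qquad E=\bigoplus_{p\in P}\mathbb Kt_p,
$$
where $P$ permutes the new basis vectors by left translation of the indices. We extend $\chi$ to $\tilde K$ by $\chi(z'_p)=0$. Each of the formulas
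$$
t_p\cdot k=k+\chi(k)z_p\qquad\text{and}\qquad t_p\cdot k=k+\chi(k)z'_p
$$
defines a family of commuting involutions of $\tilde K$, and hence an action of $E$. Denote by $H$ and $H'$ the respective semidirect products $\tilde K\rtimes E$. Since $P$ preserves $\chi$, it acts on $H$ and on $H'$ by automorphisms.

\begin{lemma}\label{iso}
There is a trace preserving $*$-isomorphism $L(H'\rtimes P)\to L(H\rtimes P)$ which is the identity on $L(\tilde K)$.
\end{lemma}

{\it Proof.} It suffices to construct a $P$-equivariant isomorphism $L(H')\to L(H)$ with these properties. Denote by $u_g$ the canonical unitaries of $L(H)$. The kernel of $\chi$ in $\tilde K$ is central in $H$. We identify its von Neumann algebra with $L^\infty(\mathcal X)$, where $\mathcal X$ is the dual group, and define $x_p,x'_p:\mathcal X\to\mathbb K$ by $u_{z_p}=(-1)^{x_p}$ and $u_{z_p'}=(-1)^{x'_p}$. Then
\begin{equation}\label{comm}
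u_{t_p}u_ku_{t_p}^*=(-1)^{\chi(k)x_p}u_k,\text{ for all }k\in\tilde K.
\end{equation}

Call $p\in P$ {\it marked} at $\omega\in\mathcal X$ if $x_p(\omega)=x'_p(\omega)=1$. There is an infinite set of indices $p$ for which the vectors $z_p$ are linearly independent. For these indices, the pairs $(x_p,x'_p)$ are independent and uniformly distributed. So at almost every $\omega$ there is a marked element.

Fix an enumeration of $P$. Let $m_\omega(p)=pq$, where $q$ is the first element such that $pq$ is marked at $\omega$. Define a linear map $L_\omega:E\to E$ by
$$
L_\omega(t_p)=t_p+(x_p(\omega)+x'_p(\omega))\,t_{m_\omega(p)}.
$$
It fixes $t_p$ whenever $p$ is marked, and hence $L_\omega^2={\rm id}$. For $t\in E$, put
$$
v_t=\sum_{s\in E}1_{\{\omega\mid L_\omega(t)=s\}}\,u_s\in L(H).
$$
Since $L^\infty(\mathcal X)$ is central and every $L_\omega$ is linear, $t\mapsto v_t$ is a unitary representation of $E$. As $x_{m_\omega(p)}(\omega)=1$, equation \eqref{comm} gives
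$$
v_{t_p}u_kv_{t_p}^*=(-1)^{\chi(k)(x_p+(x_p+x'_p))}u_k=u_{k+\chi(k)z'_p},\text{ for all }k\in\tilde K.
$$
Thus, $(k,t)\mapsto u_kv_t$ is a unitary representation of $H'$.

If $t\neq0$, then $L_\omega(t)\ne0$ almost everywhere, so $v_t$ is orthogonal to $L(\tilde K)$. Hence, $u_kv_t$ has trace zero unless $k=0$ and $t=0$, and the representation extends to a trace preserving embedding $L(H')\to L(H)$. It is onto, because $L_\omega^2={\rm id}$ implies that $u_t=\sum_{s}1_{\{\omega\mid L_\omega(t)=s\}}v_s$.

Finally, an element $q\in P$ sends the functions $x_p,x_p'$ to $x_{qp},x'_{qp}$. Therefore, it sends $1_{\{m_\omega(p)=p'\}}$ to $1_{\{m_\omega(qp)=qp'\}}$, and $v_{t_p}$ to $v_{t_{qp}}$. This proves the equivariance.
\hfill$\blacksquare$

\subsection{End of the proof of Theorem \ref{C}}

Define
$$
\Gamma=(K\rtimes G)*_K(H\rtimes P)\qquad\text{and}\qquad\Lambda=(K\rtimes G)*_K(H'\rtimes P).
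$$
Both groups are generated by $G$, $P$, $z'_e$, $t_e$ and one basis vector of $K$, so they are finitely generated. By Lemma \ref{iso},
$$
L(\Lambda)=L(K\rtimes G)*_{L(K)}L(H'\rtimes P)\cong L(K\rtimes G)*_{L(K)}L(H\rtimes P)=L(\Gamma).
$$

{\bf Claim 1.} The groups $\Gamma$ and $\Lambda$ are icc, and $\Gamma$ is inner amenable.

{\it Proof of Claim 1.} The subgroup $K$ is normal in $\Gamma$. The quotient is a free product of two infinite groups, hence icc. The non-zero elements of $K$ have infinite $P$-orbits. Thus, $\Gamma$ is icc. Then $L(\Lambda)$ is a factor, so $\Lambda$ is icc as well.

The group $\Gamma$ is generated by $\tilde K$, $G$, $P$ and $t_e$. Under conjugation, $\tilde K$ acts trivially on $K$, while $t_e$ acts by $k\mapsto k+\chi(k)z$. So any weak$^*$ limit point of the measures from Lemma \ref{module}(3) is a conjugation invariant mean on $\Gamma$ that vanishes on finite sets.
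\hfill$\square$

{\bf Claim 2.} The group $\Lambda$ is not inner amenable.

{\it Proof of Claim 2.} Assume that $\mm$ is a conjugation invariant mean on $\Lambda\setminus\{e\}$. We first check that $\mm(K)=1$, which is a known fact about amalgams, see \cite{DTW19}. Write $\Lambda=\Lambda_1*_K\Lambda_2$ for the above decomposition. Every $g\in\Lambda\setminus K$ has a reduced form $c_1\cdots c_m$, with letters taken alternately from $\Lambda_1\setminus K$ and $\Lambda_2\setminus K$, and the coset $c_1K$ depends only on $g$. Let $S_i$ be the set of those $g$ for which $c_1\in\Lambda_i$.

If $a\in\Lambda_1\setminus K$, then every element of $aS_2a^{-1}$ has a reduced form that begins with $a$. Since $[\Lambda_1:K]=\infty$, the set $S_2$ has infinitely many pairwise disjoint conjugates, and so $\mm(S_2)=0$. In the same way, $\mm(S_1)=0$. Hence, $\mm(K)=1$.

If $k\in K$ and $\chi(k)=1$, then in $\Lambda$ we have $t_ekt_e^{-1}=k+z'_e\notin K$. Therefore, $\mm(\{k\in K\mid\chi(k)=1\})=0$. So $\mm$ is a $G$-invariant mean on $K\setminus\{0\}$ which gives full measure to $\ker\chi$. This contradicts Lemma \ref{module}(2).
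\hfill$\square$

The two claims complete the proof of Theorem \ref{C}.
\hfill$\blacksquare$

\end{document}
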